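# A recognition principle for $E_n$-operads

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge 3$. We prove that a topological operad is weakly equivalent to the little $n$-cubes operad $E_n$ if and only if its spaces have the homotopy types of the configuration spaces of $\mathbb R^n$ and it receives a map from an $E_{n-1}$-operad. This supplies a recognition principle in the range $3\le n<\infty$ left open by Boardman–Vogt and Fiedorowicz. We also prove that the derived mapping space $\mathrm{Map}(E_{n-1},E_n)$ is equivalent to the space of orientation-preserving automorphisms of $E_n$. This is an integral form of the algebraic Cerf lemma of Turchin and Willwacher.

## 1. Introduction

An *$E_n$-operad* is a topological operad connected to $E_n$ by a zigzag of operad maps that are weak homotopy equivalences in each arity. The recognition problem asks for a homotopy-theoretic characterisation of these operads.

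### Previous results

For $n=1$ and $n=\infty$ the problem was solved by Boardman and Vogt [BV]. For $n=2$ it was solved by Fiedorowicz, who uses a map from an $E_1$-operad to make the universal covers into a braided operad; see [Fi] and [MS, Proposition 8.2]. Fiedorowicz points out in [Fi] that "there is nothing like a recognition principle for $E_n$ operads for $3\le n<\infty$".

In that range, the available criteria require a combinatorial structure compatible with all operad compositions. Berger [Be] uses cellular decompositions over the complete graph operad (see also [BM, Sc]), and Batanin [Ba] uses symmetrisations of contractible $n$-operads. Rationally, Fresse and Willwacher [FW] proved that for $n\ge3$ the operad $E_n$ is determined by its homology as a Hopf operad, with an additional hypothesis when $4\mid n$.

Maps $E_{n-1}\to E_n$ have been understood rationally. Turchin and Willwacher [TW] compared the deformation complexes of $E_{n-1}\to E_n$ and $E_n\to E_n$ in characteristic zero; this is their algebraic Cerf lemma. Fresse, Turchin and Willwacher [FTW, Corollaries 5 and 8] described the nondegenerate parts of $\mathrm{Map}(E_{n-1},E_n^{\mathbb Q})$ and $\mathrm{Map}(E_n,E_n^{\mathbb Q})$ by the same graph homology. Integrally, Horel, Krannich and Kupers [HKK] proved that every endomorphism of $E_n$ is an equivalence.

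### New results

Consider the following condition on an operad $P$.

> $(H_n)$ The spaces $P(0)$ and $P(1)$ are contractible and $P(2)\simeq S^{n-1}$. Every $P(k)$ is simply connected, and $H_*(P(k);\mathbb Z)$ is free abelian of total rank $k!$.

**Theorem A.** *Let $n\ge3$. For a topological operad $P$ the following are equivalent.*

1. *$P$ is an $E_n$-operad.*
2. *$P(k)\simeq \mathrm{Conf}_k(\mathbb R^n)$ for all $k\ge0$, and $P$ receives a map from an $E_{n-1}$-operad.*
3. *$P$ satisfies $(H_n)$ and receives a map from an $E_{n-1}$-operad.*

The equivalences in (2) need not be equivariant or compatible with composition. Nothing is assumed about the map from the $E_{n-1}$-operad. I do not know whether its existence is automatic.

By induction, Theorem A reduces recognition to Fiedorowicz's criterion together with the homotopy types of individual spaces.

**Corollary B.** *For $n\ge 3$, an operad $P$ is an $E_n$-operad if and only if there are operad maps $P_2\to P_3\to\dots\to P_n=P$ such that $P_2$ is an $E_2$-operad and $P_j(k)\simeq\mathrm{Conf}_k(\mathbb R^j)$ for all $j\ge3$ and $k\ge 0$.*

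Theorem A follows from a sharper statement. All mapping spaces are derived.

**Theorem C.** *Let $n\ge3$ and let $P$ satisfy $(H_n)$.*

(a) *Every map $E_n\to P$ is an equivalence.*

(b) *The homotopy fibre of the restriction map $\mathrm{Map}(E_n,P)\to\mathrm{Map}(E_{n-1},P)$ over every point is equivalent to $S^0$.*

Let $\mathrm{SAut}(E_n)$ be the space of automorphisms of $E_n$ that have degree $+1$ on $E_n(2)\simeq S^{n-1}$.

**Corollary D (integral Cerf lemma).** *For $n\ge3$, restriction is an equivalence*
$$\mathrm{SAut}(E_n)\xrightarrow{\ \simeq\ }\mathrm{Map}(E_{n-1},E_n).$$
*In particular, every map $E_{n-1}\to E_n$ is homotopic to the standard inclusion followed by an automorphism.*

### Method

A related construction appears in the paper of Hoefel, Livernet and Quesney [HLQ], which builds on Kontsevich [Ko]. They study *affine actions*: actions of an algebra $B$ on an object $V$, together with a module map $B\to V$ called the *whistle*. They show that the deformation complex of any operad under the (resolved) operad of affine actions carries a Swiss-cheese structure of one dimension higher.

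We borrow their terminology, and use a similar gain of one dimension to recognise operads. An operad $P$ under $E_{n-1}$ has a nonlinear Hochschild object $Z$, the centre of the universal $P$-algebra $A$. By the higher Deligne conjecture, in its universal form [HA, Th], $Z$ is an $E_n$-algebra acting affinely on $A$. An extension $E_n\to P$ is the same as an affine action on $A$ with invertible whistle, so we look for copies of $A$ inside $Z$.

We show that there are exactly two. For $P=E_n$ they correspond to the two sides of a hyperplane in $\mathbb R^n$. In general they exist because every binomial ring that is free of rank two is $\mathbb Z\times\mathbb Z$. A useful analogy is Müger's theorem that the Drinfeld centre of a modular category is the product of the category and its reverse.

## 2. Conventions and cited results

We work with $\infty$-categories, so limits, colimits and fibres are homotopy invariant. We regard operads as $\infty$-operads. For operads with contractible space of unary operations, this changes neither the derived mapping spaces nor the notion of equivalence [HKK, §2.3].

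From now on $m=n-1\ge2$, and $P$ satisfies $(H_n)$. The operad $E_n$ satisfies $(H_n)$ by [Co].

### The envelope

The symmetric monoidal envelope $\mathrm{Env}(P)$ has finite sets as objects, disjoint union as tensor product, and
$$\mathrm{Map}(S,T)=\coprod_{\varphi:S\to T}\ \prod_{t\in T}P(\varphi^{-1}t).$$
Write $\underline1$ for the one-point set, so that $P(T)=\mathrm{Map}(T,\underline 1)$.

Since $P(0)$ and $P(1)$ are contractible, the space of morphisms over an injection is contractible. Thus $\emptyset$ is initial and $\mathrm{Map}(\underline1,T)\simeq T$. Every presheaf $V$ on $\mathrm{Env}(P)$ has canonical *restriction* maps $V(T)\to V(S)$ for $S\subseteq T$.

### Centres

Let $\mathcal C$ be a presentable symmetric monoidal $\infty$-category whose tensor product preserves colimits in each variable. Let $\mathcal D=\mathrm{Alg}_{E_m}(\mathcal C)$. This is symmetric monoidal, and its unit is initial. Let $A\in\mathcal D$.

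**(Z1)** $E_{m+1}$-algebras in $\mathcal C$ are equivalent to associative algebras in $\mathcal D$, compatibly with the forgetful functors to $\mathcal D$ [HA, 5.1.2.2].

**(Z2)** The $\mathcal C$-tensored $\infty$-category $\mathcal M$ of $E_m$-modules over $A$ is the $\infty$-category of left modules over an algebra $U$. Its underlying object is
$$U=\int_{N}A=\operatorname*{colim}_{D\in \mathrm{Disk}_{/N}}A^{\otimes\pi_0D},\qquad N=\mathbb R^m\setminus 0$$
([Fr, Proposition 3.16]; see also [HA, §7.3.5]). Here $\mathrm{Disk}_{/N}$ is the $\infty$-category of finite disjoint unions of framed discs embedded in $N$. It is sifted [AF, Corollary 3.22].

**(Z3)** There is an associative algebra $Z$ in $\mathcal D$, the *centre* of $A$, such that $\mathrm{Alg}(\mathcal D)_{/Z}$ is equivalent to the $\infty$-category of algebras in $\mathcal D$ equipped with a left action on $A$. Its underlying object satisfies
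$$\mathrm{Map}_{\mathcal C}(V,Z)\simeq\mathrm{Map}_{\mathcal M}(A\otimes V,A),$$
naturally in $V\in\mathcal C$ [HA, 5.3.1.15 and 5.3.1.30].

### Binomial rings

A *binomial ring* is a torsion-free commutative ring closed under the operations $a\mapsto\binom ak$. We use the $\infty$-category $\mathrm{DBin}$ of derived binomial rings of Kubrak, Shuklin and Zakharov [KSZ]. Related integral models of spaces are due to Ekedahl, Toën, Horel [Ho] and Antieau [An]. The following results are proved in [KSZ] and summarised in §1.3 there.

**(B1)** $\mathrm{DBin}$ is the $\infty$-category of algebras over a monad on the unbounded derived category $D(\mathbb Z)$. It has limits and colimits, and $\mathbb Z$ is initial. The forgetful functor to $D(\mathbb Z)$ preserves limits and sifted colimits. The forgetful functor to $E_\infty$-algebras over $\mathbb Z$ preserves all colimits.

**(B2)** On torsion-free abelian groups this monad is the ordinary free binomial ring monad. Hence the full subcategory of $\mathrm{DBin}$ on the objects that are torsion-free and concentrated in degree $0$ is the ordinary category of binomial rings.

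**(B3)** For a space $X$, the cochains $C^*(X)=\lim_X\mathbb Z$ form a derived binomial ring. If $X$ is simply connected and of finite type, the natural map $X\to\mathrm{Map}_{\mathrm{DBin}}(C^*(X),\mathbb Z)$ is an equivalence.

## 3. The cohomology of $P$

Choose a generator $\omega\in H^m(P(2);\mathbb Z)$. For distinct $a,b\in T$, let $\omega_{ab}\in H^m(P(T))$ be its pullback along restriction to the ordered pair $(a,b)$.

Let $\alpha:T'\to T$ be a morphism of $\mathrm{Env}(P)$ lying over $\varphi$. Because morphisms over an injection are unique, pullback along $P(\alpha):P(T)\to P(T')$ sends
$$\omega_{ab}\longmapsto\omega_{\varphi(a)\varphi(b)}\qquad\text{whenever }\varphi(a)\ne\varphi(b).\tag{1}$$

**Lemma 3.1.** *Let $x\notin T$ and let $\pi:P(T\sqcup x)\to P(T)$ be restriction.*

(a) *$H^*(P(T\sqcup x))$ is a free $H^*(P(T))$-module on $1$ and the classes $\omega_{tx}$, $t\in T$.*

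(b) *The fibre of $\pi$ is simply connected and of finite type. Its reduced cohomology is concentrated in degree $m$, with basis the restrictions of the $\omega_{tx}$.*

*Proof.* The case $T=\emptyset$ is trivial. For $t\in T$, operad composition gives
$$c_t:P(T)\times P(\{t,x\})\to P(T\sqcup x),\qquad (b,q)\mapsto b\circ_tq .$$
Since $P(0)$ and $P(1)$ are contractible,
$$\pi c_t\simeq \mathrm{pr}_1,\qquad c_t^*\omega_{tx}=1\times\omega,\qquad c_t^*\omega_{t'x}=\omega_{t't}\times1\quad(t'\neq t).$$

Suppose that $\pi^*a+\sum_t\pi^*a_t\cdot\omega_{tx}=0$ with coefficients in $\mathbb F_p$. Apply $c_t^*$ and take the coefficient of $1\times\omega$. This gives $a_t=0$ for every $t$. Then $a=0$, because $\pi$ has a section up to homotopy.

So the map $H^*(P(T))^{\oplus(|T|+1)}\to H^*(P(T\sqcup x))$ defined by the proposed basis is injective modulo every prime. Both groups are free of rank $(|T|+1)!$, so it is an isomorphism. This proves (a).

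The base and total space of $\pi$ are simply connected and of finite type, and $\pi$ has a section. Hence the fibre is simply connected and of finite type. By (a), the Eilenberg–Moore spectral sequence identifies its cohomology with $\mathbb Z\otimes_{H^*(P(T))}H^*(P(T\sqcup x))$. This proves (b). ∎

By induction, $H^*(P(k))$ has as a basis the monomials
$$\omega_{i_1j_1}\cdots\omega_{i_rj_r},\qquad j_1<\dots<j_r,\quad i_a<j_a. \tag{2}$$
In particular it vanishes above degree $(k-1)m$.

## 4. Proof of Theorem C(a)

The use of the Borel spectral sequence below follows [HKK]. Since $P(p)$ is not known to be equivalent to a finite free $\Sigma_p$-complex, we need an additional step.

Let $g:E_n\to P$ have degree $d$ in arity $2$. Then $g^*$ sends a monomial (2) of length $r$ to $d^r$ times the corresponding monomial for $E_n$. If $d=\pm1$, then $g$ is a homology equivalence of simply connected spaces in each arity, and we are done.

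Otherwise, choose a prime $p$ dividing $d$, and use $\mathbb F_p$-coefficients for the rest of this section. Then $g^*$ vanishes in positive degrees.

Let the cyclic group $G=C_p$ act on $T=\{1,\dots,p\}$, and write $H_G^*$ for Borel cohomology. Let $u\in H^*(BG)$ be the polynomial generator, of degree $1$ if $p=2$ and of degree $2$ otherwise. Multiplication by $u$ is injective on $H^*(BG)$.

**Step 1: $u$ is nilpotent in $H^*_G(P(T))$.**

By Lemma 3.1(a), the map $\pi^*:H^*(P(T))\to H^*(P(T\sqcup x))$ is injective, and its cokernel is a finite-dimensional free $\mathbb F_p[G]$-module. The relative Borel cohomology of $\pi$ is therefore finite-dimensional. So for every $\gamma\in H_G^*(P(T\sqcup x))$, the class $u^j\gamma$ lies in the image of $\pi^*$ for large $j$.

Consider the equivariant maps
$$P(T)\times P(2)\xrightarrow{\ c\ }P(T\sqcup x)\xrightarrow{\ \nu\ }P(2)^T .$$
Here $c(b,q)=q\circ_1b$, and $\nu$ restricts to the pairs $(t,x)$. The map $\pi c$ differs from $\mathrm{pr}_1$ only by composition with unary operations. The same holds for $\nu c$ and $\Delta\,\mathrm{pr}_2$, where $\Delta$ is the diagonal. The spaces $P(1)$ and $P(1)^T$ are contractible and contain the identity operations as a fixed point. So on Borel cohomology,
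$$(\pi c)^*=\mathrm{pr}_1^*,\qquad(\nu c)^*=(\Delta\,\mathrm{pr}_2)^*.$$

Steenrod's external power $\mathcal P\omega\in H_G^{pm}(P(2)^T)$ satisfies
$$\Delta^*\mathcal P\omega=\alpha\times1+\lambda\, u^{h}\times\omega$$
for some $\alpha\in H^*(BG)$ and $\lambda\in\mathbb F_p^\times$, where $u^h$ has degree $(p-1)m$ [SE, Chapter VII]. This is the identity $P^0=\mathrm{id}$ for the reduced powers, or $Sq^0=\mathrm{id}$ when $p=2$.

Choose $j$ and $\beta$ with $u^j\nu^*\mathcal P\omega=\pi^*\beta$. Applying $c^*$ and taking the coefficient of $\omega$ gives $u^{j+h}=0$ in $H^*_G(P(T))$.

**Step 2: comparison with $E_n$.**

By Cohen's presentation [Co], $H^*(E_n(T))$ is a direct sum indexed by the partitions of $T$. The summand of a partition is spanned by the monomials in the $\omega_{ab}$ whose graphs have its blocks as connected components. If there are $k$ blocks, it lies in degree $(p-k)m$.

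The group $G$ acts freely on the set of partitions with $1<k<p$. Hence $H^q(E_n(T))$ is a free $\mathbb F_p[G]$-module for $0<q<(p-1)m$. The corresponding rows of the Borel spectral sequence of $E_n(T)$ are killed by $u$, whereas $u$ acts injectively on the bottom row. It follows inductively that no differential $d_r$ with $r\le(p-1)m$ hits the bottom row.

In the spectral sequence of $P(T)$ there are no rows above $(p-1)m$. By Step 1, some power $u^\ell$ therefore equals $d_r(y)$, with $2\le r\le(p-1)m+1$ and $y$ in a positive row. The map $g^*$ vanishes on positive rows and is the identity on the bottom row of the second page. Thus $u^\ell=d_r(g^*y)=0$ on page $r$ for $E_n(T)$. But the bottom row is still $H^*(BG)$ on that page. This contradiction proves Theorem C(a). ∎

## 5. Extensions as affine actions

Let $\mathcal C$ be the $\infty$-category of presheaves of spaces on $\mathrm{Env}(P)$, with Day convolution. The Yoneda embedding $y$ is symmetric monoidal, and the unit is $\mathbf 1=y(\emptyset)$. Put $A=y(\underline1)$. Then
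$$A(T)=P(T),\qquad A^{\otimes T}=y(T),\qquad \mathrm{Map}_{\mathcal C}(A^{\otimes T},A)=P(T).$$
So $P$ is the endomorphism operad of $A$. We will repeatedly use that
$$\mathrm{Map}_{\mathcal C}(A,A)\simeq *, \ \text{ so every endomorphism of }A\text{ is an equivalence.}\tag{3}$$

Fix $f:E_m\to P$. It makes $A$ an $E_m$-algebra, and we use the notation $\mathcal D,\mathcal M,U,Z$ of §2. Let $\mathrm{Ext}(f)$ be the fibre over $f$ in Theorem C(b). By (Z1), it is the space of associative algebra structures on the object $A\in\mathcal D$.

Since $\mathbf 1$ is initial in $\mathcal D$, every action of an algebra $B$ on an object $V\in\mathcal D$ is canonically affine. Its whistle is $B\simeq B\otimes\mathbf 1\to B\otimes V\to V$.

**Lemma 5.1.** *$\mathrm{Ext}(f)$ is equivalent to the $\infty$-groupoid of maps of $E_n$-algebras $B\to Z$ such that $B\simeq A$ in $\mathcal C$.*

*Proof.* Consider the cartesian fibration $\mathrm{LMod}(\mathcal D)\to\mathrm{Alg}(\mathcal D)$, $(B,V)\mapsto B$. In the fibre over $B$, the module $B$ is initial, because it is free on the initial object $\mathbf 1$. Hence $B\mapsto(B,B)$ is fully faithful. Its essential image consists of the actions whose whistle is an equivalence.

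Taking fibres over $A\in\mathcal D$, we find that $\mathrm{Ext}(f)$ is the $\infty$-groupoid of actions on $A$ with invertible whistle. By (3), the whistle is invertible exactly when $B\simeq A$ in $\mathcal C$. Now apply (Z3). ∎

Next we remove the part of $Z$ in arity zero. Let $e\in Z(\emptyset)$ be the unit, and define
$$Z'(S)=\mathrm{fib}_e\big(Z(S)\to Z(\emptyset)\big).$$

**Lemma 5.2.** *$Z'$ is an $E_n$-algebra, and Lemma 5.1 holds with $Z'$ in place of $Z$.*

*Proof.* Evaluation at $\emptyset$ is the colimit-preserving symmetric monoidal functor from $\mathcal C$ to spaces induced by $\mathrm{Env}(P)\to *$. Its right adjoint is the constant presheaf functor $\kappa$. The adjunction lifts to $E_n$-algebras, so $Z'=Z\times_{\kappa Z(\emptyset)}\kappa(*)$ is a pullback of $E_n$-algebras.

If $B(\emptyset)\simeq *$, then $\mathrm{Map}_{E_n}(B,\kappa K)\simeq\mathrm{Map}_{E_n}(*,K)\simeq *$ for every $E_n$-space $K$. For such $B$ we therefore have $\mathrm{Map}_{E_n}(B,Z')\simeq\mathrm{Map}_{E_n}(B,Z)$. ∎

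An operation $o\in E_n(k)$ and points $z_a\in Z'(S_a)$ define a point $o(z_1,\dots,z_k)\in Z'(S_1\sqcup\dots\sqcup S_k)$. It is the composite $\bigotimes_a y(S_a)\to Z'^{\otimes k}\to Z'$. Up to homotopy,
$$o(z_1,\dots,z_k)\ \text{ restricts to }z_a\text{ on }S_a.\tag{4}$$
Indeed, restriction replaces each other $z_b$ by a map $\mathbf 1\to Z'$. That map is the unit, because $Z'(\emptyset)\simeq*$.

## 6. The fibres of the centre

Fix a finite set $S$, an element $x\notin S$, and a point $z\in Z(S)$. Put $s=|S|$. In this section we study
$$Y_z=\mathrm{fib}_z\big(Z(S\sqcup x)\to Z(S)\big).$$

### A sifted indexing category

Let $\mathrm{Fr}=U\otimes-:\mathcal C\to\mathcal M$ be the free module functor. Let $I\subset\mathcal M_{/A}$ be the full subcategory on the maps $\mathrm{Fr}(yT)\to A$. Its objects are pairs $(T,b)$ with $b\in P(T)$.

These objects generate $\mathcal M_{/A}$ under colimits. The functor corepresented by $(T,b)$ sends $W\to A$ to the fibre of $W(T)\to P(T)$ over $b$, so it preserves all colimits. By [HTT, 5.1.6.11],
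$$\mathcal M_{/A}\simeq\mathrm{PSh}(I).$$
A functor $\Phi$ from $I$ to a cocomplete $\infty$-category therefore has a colimit-preserving extension $\Phi_!$ to $\mathcal M_{/A}$. Since $A$ is terminal, $\Phi_!(A)=\operatorname{colim}_I\Phi$.

We will use the bar resolution in $\mathcal M_{/A}$:
$$A\simeq\operatorname*{colim}_{[k]\in\Delta^{op}}\mathrm{Fr}(V_k),\qquad V_k=U^{\otimes k}\otimes A.\tag{5}$$

**Lemma 6.1.** *Each $V_k$ is a sifted colimit of representable presheaves. Moreover, $V_k(\emptyset)\simeq*$ and $V_k(\underline1)\simeq *\sqcup\coprod_k S^{m-1}$.*

*Proof.* By (Z2), $V_k$ is the colimit of $y(\pi_0D_1\sqcup\dots\sqcup\pi_0D_k\sqcup\underline1)$ over the sifted $\infty$-category $(\mathrm{Disk}_{/N})^k$. Sifted $\infty$-categories are weakly contractible. Also $y(T)(\emptyset)\simeq*$ and $y(T)(\underline1)\simeq T$, naturally in $T$. It remains to note that
$$\operatorname*{colim}_{D\in\mathrm{Disk}_{/N}}\pi_0D\simeq\operatorname*{colim}_{D\in\mathrm{Disk}_{/N}}\mathrm{Emb}^{fr}(\mathbb R^m,D)\simeq\mathrm{Emb}^{fr}(\mathbb R^m,N)\simeq S^{m-1}.$$
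The middle equivalence expresses the presheaf $\mathrm{Emb}^{fr}(-,N)$ as a colimit of representables. ∎

**Lemma 6.2.** *The $\infty$-category $I$ is sifted.*

*Proof.* Consider the objects $W\in\mathcal M_{/A}$ for which $\Phi\mapsto\Phi_!(W)$ preserves finite products of space-valued functors. This class contains $I$, and it is closed under sifted colimits. By Lemma 6.1 it contains each $\mathrm{Fr}(V_k)$, so by (5) it contains $A$. Thus $\operatorname{colim}_I$ preserves finite products.

Apply this to the functors corepresented by $i,j\in I$. It shows that $I_{i/}\times_II_{j/}$ is weakly contractible. So the diagonal of the nonempty $\infty$-category $I$ is cofinal, by [HTT, 4.1.3.1]. ∎

### The fibre as a limit

Let $A_S\in\mathcal M$ be the cotensor of $A$ with $y(S)$. Its underlying presheaf is $A_S(T)=P(T\sqcup S)$. By (Z3),
$$Z(S)\simeq\mathrm{Map}_{\mathcal M}(A,A_S),\tag{6}$$
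naturally in $S\in\mathrm{Env}(P)$.

Regard $z$ as a module map $A\to A_S$, and form the pullback
$$X_z=A\times_{A_S}A_{S\sqcup x}\ \in\ \mathcal M_{/A}\simeq\mathrm{PSh}(I).$$
Then
$$Y_z\simeq\mathrm{Map}_{\mathcal M_{/A}}(A,X_z)\simeq\lim_{I^{op}}X_z.\tag{7}$$

The space $X_z(T,b)$ is the fibre of $P(T\sqcup S\sqcup x)\to P(T\sqcup S)$ over $z(b)$. By Lemma 3.1 it is simply connected and of finite type. Its only nonzero reduced cohomology group is
$$L(T,b):=H^m(X_z(T,b))=\mathbb Z\{\omega_{ax}:a\in T\sqcup S\}.$$
This defines a functor $L:I\to\mathrm{Ab}\subset D(\mathbb Z)$.

**Lemma 6.3.** *The homology of $\operatorname{colim}_IL$ is $\mathbb Z^s$ in degree $0$, is $\mathbb Z$ in degree $m$, and vanishes otherwise.*

*Proof.* Restrict $L$ along the functor $\mathrm{Env}(P)_{/\underline1}\to I$ induced by $\mathrm{Fr}$. By (1), the restriction is $(T,b)\mapsto\mathbb Z[T]\oplus\mathbb Z^s$, where a morphism acts on $\mathbb Z[T]$ by its underlying map of sets and on $\mathbb Z^s$ by the identity. It follows that
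$$L_!(\mathrm{Fr}\,V)\simeq C_*(V(\underline1))\oplus C_*(V(\emptyset))^{\oplus s}\qquad\text{for }V\in\mathcal C_{/A},$$
because both sides preserve colimits and they agree as functors on representables.

Apply $L_!$ to (5). By Lemma 6.1, the simplicial abelian group $[k]\mapsto H_q(L_!\mathrm{Fr}V_k)$ is degreewise free. Its rank in simplicial degree $k$ is

- $s+1+k$ if $q=0$;
- $k$ if $q=m-1$;
- $0$ for all other $q$.

By the Dold–Kan correspondence, this rank equals $\sum_j\binom kj r_j$, where $r_j$ is the rank of the normalised complex in degree $j$. So the normalised first page of the spectral sequence of the geometric realisation has only three nonzero entries:
$$E^1_{0,0}=\mathbb Z^{s+1},\qquad E^1_{1,0}=\mathbb Z,\qquad E^1_{1,m-1}=\mathbb Z .$$
The only possible differential is $d^1:E^1_{1,0}\to E^1_{0,0}$.

Let $i_1=(\underline1,\mathrm{id})$ and $i_0=(\emptyset,*)$. The surjection $E^1_{0,0}\to H_0(\operatorname{colim}L)$ is the canonical map out of $L(i_1)$. There is a morphism $i_1\to i_0$ in $I$, because $\mathrm{Map}_{\mathcal M}(\mathrm{Fr}A,\mathrm{Fr}\mathbf 1)=U(\underline1)$ is nonempty and $\mathrm{Map}_{\mathcal M}(\mathrm{Fr}A,A)=P(1)$ is contractible. So the surjection factors through $L(i_0)=\mathbb Z^s$.

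Thus the cokernel of $d^1:\mathbb Z\to\mathbb Z^{s+1}$ is generated by $s$ elements. This forces $d^1(1)$ to be a primitive vector. Hence $d^1$ is injective with cokernel $\mathbb Z^s$, and the lemma follows. ∎

Define the derived binomial ring
$$R_z=\operatorname*{colim}_{i\in I}C^*(X_z(i)).$$

**Proposition 6.4.** *There is an equivalence $Y_z\simeq\mathrm{Map}_{\mathrm{DBin}}(R_z,\mathbb Z)$. The group $H^0(R_z)$ is free of rank $2$, with a basis containing $1$. Moreover $H^m(R_z)\cong\mathbb Z^s$, and all other cohomology groups of $R_z$ vanish.*

*Proof.* The equivalence follows from (7) and (B3).

By Lemma 6.2 and (B1), the colimit defining $R_z$ is computed in $D(\mathbb Z)$. Take the colimit of the natural cofibre sequences $\mathbb Z\to C^*(X_z(i))\to L(i)[-m]$. Since $I$ is weakly contractible, we obtain a cofibre sequence
$$\mathbb Z\xrightarrow{\ 1\ } R_z\to(\operatorname{colim}_IL)[-m].$$
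By Lemma 6.3, the last term has cohomology $\mathbb Z$ in degree $0$ and $\mathbb Z^s$ in degree $m$, and no other cohomology. The long exact sequence gives the result. ∎

## 7. The two copies of $A$ in the centre

**Proposition 7.1.** *Take $S=\emptyset$ and $z=e$. Then $R_e\cong\mathbb Z\times\mathbb Z$, and hence $Z'(\underline1)\simeq S^0$.*

*Proof.* By Proposition 6.4 and (B2), $R_e$ is an ordinary binomial ring of the form $\mathbb Z[t]/(t^2+bt+c)$.

For each prime $p$, the polynomial $(X^p-X)/p$ is integer-valued, so it is an integer combination of binomial coefficients. Hence $a^p=a$ for all $a\in R_e/p$. In particular $R_e/p$ is reduced, so $p$ does not divide the discriminant $b^2-4c$.

The discriminant is therefore $\pm1$. It is congruent to $0$ or $1$ modulo $4$, so it equals $1$. The two roots are then consecutive integers, and $R_e\cong\mathbb Z\times\mathbb Z$.

By Proposition 6.4 and (B2), $Z'(\underline1)=Y_e$ is the discrete set of ring maps $R_e\to\mathbb Z$. This set has two elements. ∎

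Call the two points $+$ and $-$. Each $\varepsilon\in\{+,-\}$ corresponds by the Yoneda lemma to a map $j_\varepsilon:A\to Z'$ in $\mathcal C$.

Let $Z'_\varepsilon(S)\subseteq Z'(S)$ be the union of the components whose restriction to every one-point subset of $S$ is $\varepsilon$. Since $\mathrm{Map}(\underline 1,S)\simeq S$, this defines a subpresheaf of $Z'$, and $j_\varepsilon$ factors through it.

**Proposition 7.2.** *The map $j_\varepsilon:A\to Z'_\varepsilon$ is an equivalence.*

*Proof.* We use induction on the arity. Both sides are contractible at $\emptyset$. Suppose that $P(S)\to Z'_\varepsilon(S)$ is an equivalence. Choose $b\in P(S)$ and put $z=j_\varepsilon(b)$.

The fibre of $Z'(S\sqcup x)\to Z'(S)$ over $z$ is $Y_z$. Restriction to $\{x\}$ decomposes it as $Y_z=Y^+\sqcup Y^-$, and $Y^\varepsilon$ is the fibre of $Z'_\varepsilon(S\sqcup x)\to Z'_\varepsilon(S)$. Let $F$ be the fibre of $P(S\sqcup x)\to P(S)$ over $b$. It suffices to show that the map $F\to Y^\varepsilon$ induced by $j_\varepsilon$ is an equivalence.

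*Splitting $R_z$.* Forgetting $S$ gives a map $X_z\to X_e$, whose limit is the restriction $Y_z\to Y_e=\{+,-\}$. It induces a map $\mathbb Z\times\mathbb Z=R_e\to R_z$. Let $R^{\pm}$ be the pushouts of $R_z$ along the two maps $R_e\to\mathbb Z$. Then
$$Y^\pm\simeq\mathrm{Map}_{\mathrm{DBin}}(R^\pm,\mathbb Z).$$
By (B1), $R^\pm=R_z\otimes_{R_e}\mathbb Z$. Hence $H^*(R_z)=H^*(R^+)\times H^*(R^-)$.

Both $Y^+$ and $Y^-$ are nonempty: by (4), the products $o(z,\pm)$ with $o\in E_n(2)$ give points in them. So both rings $H^0(R^\pm)$ map to $\mathbb Z$ and are nonzero. By Proposition 6.4, it follows that

- $H^0(R^\varepsilon)\cong\mathbb Z$;
- $H^m(R^\varepsilon)$ is free of rank at most $|S|$;
- $R^\varepsilon$ has no other cohomology.

*Comparison with $F$.* The map $F\to Y^\varepsilon$ is adjoint to a map $\rho:R^\varepsilon\to C^*(F)$ in $\mathrm{DBin}$. We claim that $\rho$ is surjective on cohomology.

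In (6), precomposition with the map $i_0:\mathrm{Fr}(\mathbf 1)\to A$ defines a map of presheaves $w:Z\to A$. On fibres, $w$ induces the projection $Y_z=\lim X_z\to X_z(i_0)$. By (3), the composite $A\xrightarrow{j_\varepsilon}Z'\to Z\xrightarrow{w}A$ is an equivalence. Hence so is the induced map of fibres $F\to Y_z\to X_z(i_0)$. On cochains this says that
$$C^*(X_z(i_0))\to R_z\to R^\varepsilon\xrightarrow{\ \rho\ }C^*(F)$$
is an equivalence, which proves the claim.

By Lemma 3.1, $F$ has cohomology $\mathbb Z$ in degree $0$ and $\mathbb Z^{|S|}$ in degree $m$. Comparing ranks shows that $\rho$ is an isomorphism on cohomology, and hence an equivalence. By (B3),
$$F\simeq\mathrm{Map}_{\mathrm{DBin}}(C^*(F),\mathbb Z)\simeq\mathrm{Map}_{\mathrm{DBin}}(R^\varepsilon,\mathbb Z)\simeq Y^\varepsilon ,$$
and this composite is the given map. ∎

## 8. Proofs of the remaining statements

**Proof of Theorem C(b).** The slice $\mathcal C_{/Z'}$ is $E_n$-monoidal, and its $E_n$-algebras are the $E_n$-algebras over $Z'$ [HA, §2.2.2]. The product along $o\in E_n(k)$ of objects $B_a\to Z'$ is the composite $\bigotimes_aB_a\to Z'^{\otimes k}\xrightarrow{o}Z'$.

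By Lemma 5.2, $\mathrm{Ext}(f)$ is the $\infty$-groupoid of $E_n$-algebras in this slice whose underlying object $B\to Z'$ satisfies $B\simeq A$. By (3) and Proposition 7.1, the $\infty$-groupoid of such underlying objects is
$$\mathrm{Map}_{\mathcal C}(A,Z')\simeq\{j_+,j_-\}.$$
It remains to show that each $j_\varepsilon$ has a contractible space of $E_n$-algebra structures.

Let $k\ge0$ and $o\in E_n(k)$. The product along $o$ of $k$ copies of $j_\varepsilon$ is the point $o(\varepsilon,\dots,\varepsilon)\in Z'(\{1,\dots,k\})$. By (4) it lies in $Z'_\varepsilon$. By Proposition 7.2, the space of maps from this product to $j_\varepsilon$ in $\mathcal C_{/Z'}$ is therefore contractible.

So the full suboperad of the slice on the object $j_\varepsilon$ projects to $E_n$ by an equivalence. An algebra structure on $j_\varepsilon$ is a section of this projection, and the space of sections is contractible. Hence $\mathrm{Ext}(f)\simeq S^0$. ∎

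**Proof of Theorem A.** Assume (1). Then $P(k)\simeq\mathrm{Conf}_k(\mathbb R^n)$, and the standard inclusion gives a map to $P$ from a cofibrant replacement of $E_{n-1}$. So (2) holds.

Condition (2) implies (3), because $(H_n)$ depends only on the homotopy types of the spaces $P(k)$ and holds for $E_n$.

Assume (3). By Theorem C(b), the given derived map $E_{n-1}\to P$ extends to a map $E_n\to P$. By Theorem C(a), the extension is an equivalence. ∎

**Proof of Corollary B.** Given the chain of maps, apply the implication (2)⇒(1) of Theorem A successively to $P_3,\dots,P_n$. Conversely, apply (1)⇒(2) repeatedly to construct $P_{n-1},\dots,P_2$. ∎

**Proof of Corollary D.** Take $P=E_n$ in Theorem C. By (a), every endomorphism of $E_n$ is an automorphism, of degree $\pm1$ on $E_n(2)$. By (b), each fibre of the restriction map consists of two contractible components.

Reflection in the last coordinate is an automorphism $r$ of $E_n$. It fixes $E_{n-1}$ and has degree $-1$. If $g$ extends $f$, then so does $gr$, and the two have opposite degrees. So exactly one component of each fibre has degree $+1$. The map $\mathrm{SAut}(E_n)\to\mathrm{Map}(E_{n-1},E_n)$ therefore has contractible fibres over all points, and is an equivalence. ∎
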